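\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Kuranishi structures with a single chart]{Kuranishi structures with a single chart:\\ existence, uniqueness and optimal size}
\author{Claude}
\date{Autonomous unpublished manuscript}

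\begin{abstract}
Yang proved that a Kuranishi structure satisfying two extra conditions has a perturbation theory depending only on its class under common refinement. We classify these classes, without the extra conditions and with corners allowed. Every Kuranishi structure on a compact space is refined by one global chart, which is unique up to stabilization. We then determine the worst-case size of the smallest global chart in a class, up to a factor depending only on the isotropy. It is linear in the dimension without isotropy, and exponential with any isotropy. The proof gives the exact optimal rank in Pardon's theorem on vector bundles over compact orbispaces.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A compactified moduli space of pseudoholomorphic curves is locally the zero set of a section of a finite rank bundle over an orbifold. The dimension of this local model changes from point to point. Fukaya and Ono \cite{FO} organized the local models into a Kuranishi structure. To extract invariants from it one chooses a finite ordered cover, called a good coordinate system, and perturbs the sections inductively.

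Yang \cite{Y1} studied the dependence of this procedure on choices. He assumes two further conditions, maximality and topological matching. He constructs good coordinate systems with compatible tubular neighborhoods, proves that having a common refinement is an equivalence relation, and shows that the perturbation theory depends only on the equivalence class. Later work bears on his theorem in three ways.

(I) \emph{The hypotheses.} Fukaya--Oh--Ohta--Ono \cite{FOOOs,FOOO} construct good coordinate systems and choice-independent virtual classes without the two conditions. Yang \cite{Y2} announced that the conditions can be achieved by refinement. These theories use many charts of different dimensions. McDuff \cite{Mc} assembles a Kuranishi atlas into one space, which is a branched topological manifold.

(II) \emph{Global charts.} Abouzaid--McLean--Smith \cite{AMS} present moduli spaces of curves by one chart, and use stabilization to compare such charts. Joyce associates a derived orbifold to a Kuranishi structure \cite{J2}, and presents compact derived manifolds by one chart \cite{J1}. Pardon \cite[Remark 1.5]{Pa} records, without a detailed proof, that his theorem on vector bundles does the same for derived orbifolds. This gives a chart equivalent to the given structure in the derived sense. A refinement requires more: the given charts must embed in it, compatibly with all coordinate changes.

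(III) \emph{The size.} Pardon's theorem gives no explicit rank. Becerra and Lupercio \cite{BL1,BL2} obtained explicit ranks using Adams operations. They found the optimal rank, $16$, in dimension five for isotropy of order at most two. To my knowledge the optimal rank was not known in general, nor was the necessary size of a global chart.

For integers $L\geq1$ and $k\geq0$ put
$$D_k(L):=L^k\prod_{\ell\mid L,\ \ell\text{ prime}}\ell^{\,v_\ell(k!)},$$
where $v_\ell$ is the $\ell$-adic valuation. Throughout, $d\geq1$, $k:=\lfloor (d-1)/2\rfloor$ and $D:=D_k(L)$. Euler's function is written $\varphi$.

\begin{theorem}\label{MAIN}
Let $\K$ be a Kuranishi structure, possibly with corners, on a compact metrizable space $X$. Neither maximality nor topological matching is assumed.
\begin{enumerate}
\item $\K$ is refined by a single global chart $(V,E,s)$ \textup{(\ref{EXIST})}.
\item Any two such charts have stabilizations that are isomorphic near $X$, by an isomorphism respecting the embeddings of $\K$ \textup{(\ref{UNIQUE})}.
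\item Having a common refinement is an equivalence relation. Its classes correspond bijectively to the stable isomorphism classes of global charts, and also to the equivalence classes of \cite{Y1} \textup{(\ref{CLASS})}. The perturbation theory depends only on the class \textup{(\ref{PERT})}.
\item Suppose that $X$ has covering dimension at most $d$, that the obstruction spaces have dimension at most $r$, and that the orders of the isotropy groups divide $L$. Then the class of $\K$ contains a global chart with
$$\rank E\leq L(2D+r+d).$$
If $L$ is odd and $D>r+d$, it contains one with $\rank E\leq (L-1)D+r+d+1$ \textup{(\ref{SMALL})}.
\item If $L\geq2$ and $r\geq L+1$, there is a $\K$ as in \textup{(4)} such that every global chart in its class has
$$\rank E\geq\max\{\varphi(L)D,\ r\}.$$
If $L=1$ and $r\geq 2$, there is one for which $\rank E\geq r+d-1$ always holds \textup{(\ref{LARGE})}.
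\end{enumerate}
\end{theorem}

For $L\geq2$ we have $d\leq 2D$, so (4) and (5) agree up to a factor depending only on $L$. For an odd prime $L$ and $D>r+d$ they differ by at most $r+d+1$. For $L=1$ they differ by $3$.

The number $D$ enters through the next theorem. A complex vector bundle on an orbispace is \emph{regular} if each fiber is a positive multiple of the regular representation of the isotropy group.

\begin{theorem}\label{REGULAR}
Every compact metrizable orbispace of covering dimension at most $d$, whose isotropy groups have orders dividing $L$, carries a regular bundle of rank $LD$. On one such orbispace, the rank of every regular bundle is a multiple of $LD$. If the orders are instead bounded by $m$, both assertions hold with $L=\operatorname{lcm}(1,\dots,m)$.
\end{theorem}

For $L=2$ and $d=5$ this recovers the value $16$ of \cite{BL2}.

\specialsection*{AN OVERVIEW OF THE SINGLE-CHART THEORY}

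We never glue the charts of $\K$ into a space, so no Hausdorffness problem arises. Instead we keep the germ of the chart at each point. These germs form a sheaf of rings with partitions of unity. Treating data on a Kuranishi structure as a sheaf on $X$ is in the spirit of \cite{FOOO}. After one vector bundle has been chosen, each further choice ranges locally over a nonempty convex set, so local choices can be patched. This proves existence and uniqueness in the first half of the paper.

The second half concerns size. For the upper bound we use Adams operations, as in \cite{BL1,BL2}, one prime at a time. One case at the prime $2$ also needs the period--index theorem of Antieau and Williams \cite{AW}. The lower bound comes from the mapping torus of a self-map of $\CP^k$.

\specialsection*{KURANISHI STRUCTURES AND GLOBAL CHARTS}

\section{Kuranishi structures and refinements}

Orbifolds are smooth, Hausdorff and second countable, may have corners, and are regarded as stacks. As in \cite{FOOO}, they are effective unless we say otherwise. By Bochner's averaging argument each point has a \emph{linear chart}. This is a convex neighborhood of $0$ in $[0,\infty)^c\times\R^n$, divided by the isotropy group, which permutes the first $c$ coordinates and acts linearly on the rest. A tilde denotes the uniformizing manifold of such a chart.

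A smooth map $f$ is \emph{neat} if at each $x$ it pulls back the boundary coordinates at $f(x)$, bijectively, to positive multiples of those at $x$. An \emph{embedding} is a neat immersion that is bijective on isotropy groups and is a topological embedding on orbit spaces. Locally it is an inclusion $\tilde V\times\{0\}\subset\tilde V\times\R^j$, and averaging gives a neat equivariant retraction onto its image. Points with trivial isotropy are dense, so an embedding has no nontrivial $2$-automorphism. Hence a $2$-isomorphism between two embeddings is unique if it exists, and we then call them equal.

Let $T^\circ_xV$ be the tangent space of the corner stratum through $x$. Let ${}^bTV$ be the bundle whose sections are the vector fields tangent to all faces. The natural map ${}^bT_xV\to T_xV$ has image $T_x^\circ V$.

\begin{definition}[chart, chart embedding]
A \emph{chart} $C=(V,E,s)$ of $X$ is a section $s$ of a vector bundle $E$ over an orbifold $V$, with an identification of the orbit space of $s^{-1}(0)$ with an open subset of $X$, its \emph{footprint}. It is \emph{global} if the footprint is $X$. The \emph{obstruction space} $O_x$ at a zero $x$ is the cokernel of $ds:T^\circ_xV\to E_x$.

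An \emph{embedding} $C\to C'$ is an embedding $\phi:V\to V'$ covered by a bundle injection $\hat\phi$. It must intertwine the sections and the identifications with $X$. It must also satisfy the \emph{tangent bundle condition}: at each zero, $ds'$ induces an isomorphism $TV'/TV\to E'/E$. Equivalently, $(d\phi,\hat\phi)$ is a quasi-isomorphism from $[T^\circ_xV\to E_x]$ to $[T^\circ_xV'\to E'_x]$.
\end{definition}

\begin{definition}[Kuranishi structure, \cite{FOOO}]
A \emph{Kuranishi structure} $\K$ assigns to each $p\in X$ a chart $C_p=(V_p,E_p,s_p)$ whose footprint $X_p$ contains $p$, with $\dim V_p-\rank E_p$ independent of $p$. For each $q\in X_p$ it specifies an open neighborhood $V_{pq}$ of $q$ in $V_q$ and an embedding $\phi_{pq}:C_q|_{V_{pq}}\to C_p$, with $\phi_{pp}=\mathrm{id}$. For each zero $x\in V_{pq}$ we require $\phi_{pq}\phi_{qx}=\phi_{px}$ wherever both sides are defined. We write $G_p$ for the isotropy group of $p$.
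\end{definition}

\begin{definition}[refinement, \cite{Y1}]
An \emph{embedding} $\K\to\K'$ is a family of embeddings $C_p\to C'_p$ commuting with the coordinate changes wherever both composites are defined. We say that $\K'$ \emph{refines} $\K$ if there are embeddings $\K\leftarrow\K''\to\K'$, the first of which is open. A global chart $C$ is regarded as the Kuranishi structure with every $C_p=C$ and identity coordinate changes.
\end{definition}

\begin{definition}[stabilization]
Let $C=(V,E,s)$ be a global chart and $\pi:F\to V$ a vector bundle. The \emph{stabilization} $C[F]$ is $(F,\ \pi^*E\oplus\pi^*F,\ \pi^*s\oplus\tau)$, where $\tau$ is the tautological section. The zero section embeds $C$ in $C[F]$. Two global charts are \emph{stably isomorphic} if they have stabilizations that are isomorphic near $X$.
\end{definition}

Every bundle on the total space of $F$ is isomorphic to a pullback from $V$. So an iterated stabilization is a stabilization, and stable isomorphism is an equivalence relation.

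\begin{definition}[germ embedding]
Let $U\subset X$ be open. A \emph{germ embedding} $\iota:\K|_U\to C$ consists of a germ at $p$ of an embedding $\iota_p:C_p\to C$ for each $p\in U$. We require that a representative of $\iota_p$ satisfy $\iota_p\phi_{pq}=\iota_q$, as germs at $q$, for all $q$ near $p$.
\end{definition}

\begin{lemma}[germs suffice]\label{GERMS}
A global chart $C$ refines $\K$ if and only if there is a germ embedding $\K\to C$.
\end{lemma}

\begin{proof}
A refinement gives a germ embedding by taking germs. Conversely, represent each $\iota_p$ on a neighborhood $N_p\subset V_p$ so small that the germ relation holds at all zeros in $N_p$. Cover $X$ by finitely many compact sets $B_i$, each contained in the footprint of some $N_{p_i}$. For each $q$ choose a neighborhood $V''_q\subset N_q$ of $q$ such that, for every $i$:
\begin{enumerate}[(a)]
\item if $q\in B_i$, then $V''_q\subset\phi_{p_iq}^{-1}(N_{p_i})$ and $\iota_q=\iota_{p_i}\phi_{p_iq}$ on $V''_q$;
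\item if $q\notin B_i$, then the footprint of $V''_q$ misses $B_i$.
\end{enumerate}
With the domains $V''_{pq}:=V''_q\cap\phi_{pq}^{-1}(V''_p)$ these charts form a Kuranishi structure $\K''$, openly embedded in $\K$. Let $q$ be in the footprint of $V''_p$, and choose $i$ with $q\in B_i$. By (b), $p\in B_i$. On $V''_{pq}$ we get
$$\iota_p\phi_{pq}=\iota_{p_i}\phi_{p_ip}\phi_{pq}=\iota_{p_i}\phi_{p_iq}=\iota_q.\qedhere$$
\end{proof}

\begin{remark}[the setting of \cite{Y1}]\label{YANG}
In \cite{Y1} the charts are global quotients and the coordinate changes are equivariant maps. Compatibility holds up to the group action, which we read on each connected component. Write $\sim$ for the identification of points generated by the coordinate changes. \emph{Maximality} says that for $q\in X_p$, any identification between points of $V_q$ and $V_p$ is given by $\phi_{pq}$. \emph{Topological matching} says that two zeros are identified if they are limits of termwise identified sequences. We note two facts.
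\begin{enumerate}
\item If $\K$ has this form and satisfies both conditions, so does the $\K''$ above. Maximality is inherited because the domains are the full restricted ones. For matching, two zeros identified in $\K$ lie over one point $x\in X$, so they are identified in $\K''$ through $C''_x$.
\item Every global chart $C$ has an open substructure of this form satisfying both conditions. We use the half-radius argument of \cite{Y1}. Metrize the orbit space of $V$. Choose $\rho_p$ so that the ball of radius $2\rho_p$ about $p$ lies in a linear chart $N_p$ centered at $p$. Let $V_p$ be a linear chart centered at $p$ inside the ball of radius $\rho_p$. Use the full overlaps as domains, and suppose $q\in V_p$.

If $\rho_q\leq\rho_p$, then $V_q\subset N_p$. This inclusion lifts to an equivariant embedding of uniformizers, which we restrict. If $\rho_q>\rho_p$, then $V_p\subset N_q$, and each of $G_p,G_q$ embeds in the other. So the lift of this inclusion can be inverted on its image. In both cases $\sim$ is equality in the Hausdorff orbit space of $V$, which gives both conditions.
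\end{enumerate}
\end{remark}

\section{The orbispace and the structure sheaf}

\subsection{The orbispace}
From now on only germs matter, so we replace each $V_p$ by a linear chart $\tilde V_p/G_p$ with center $o_p$. Let $Z_p\subset\tilde V_p$ be the zero set, and let $z\in Z_p$ lie over $q\in X$. A \emph{lift at $z$} is a germ $a:(\tilde V_q,o_q)\to(\tilde V_p,z)$ lifting $\phi_{pq}$. The group $G_q$ acts freely and transitively on the lifts at $z$. So they have a common image germ $S_z$. If $b$ is a lift at a zero $w$ near $o_q$, then $ab$ is a lift at $a(w)$, by compatibility. Footprints are open, so every zero near $z$ has the form $a(w)$. Thus $S_{z'}\subset S_z$ for all zeros $z'$ near $z$.

Define a groupoid with object space $\bigsqcup_pZ_p$. If $z$ and $z'$ lie over the same $q$, an arrow $z\to z'$ is a pair $(a,a')$ of lifts at $z$ and $z'$, modulo the diagonal action of $G_q$. Representatives of $a$ and $a'$ define a sheet of arrows $(ab,a'b)$, parametrized by the zeros $w$ near $o_q$. Two sheets through one arrow agree near it. So the sheets define a topology, in which the groupoid is \'etale.

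Its restriction to $Z_p$ is the action groupoid of $G_p$, and its orbit space is the Hausdorff space $X$. It therefore presents a compact separated orbispace $\X$ in the sense of \cite{Pa}. Embeddings and germ embeddings identify these orbispaces, and also the obstruction spaces with their isotropy actions.

\subsection{The structure sheaf}
Let $\A$ be the sheaf on $\X$ whose sections are the families of germs $f_z\in C^\infty(S_z)$ obtained locally by restricting one smooth function on $\tilde V_p$. Its stalk at $z$ is $C^\infty(S_z)$, and the arrows act through $a'a^{-1}$. An invariant function on $\tilde V_p$ with compact support gives a section over $X_p$ with compact support, which extends by zero. Hence \emph{$\A$ has partitions of unity}.

A \emph{$\K$-bundle} is a locally free $\A$-module of finite rank. Near $p$ it is induced by a vector bundle on $V_p$. It restricts to a continuous bundle on $\X$. Every continuous section of this restriction is a uniform limit of $\A$-sections, by local approximation and a partition of unity.

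We use the following consequence of compactness freely. Functions, maps, bundles and subsets given as locally coherent germs along a compact set are represented on one neighborhood of it: take finitely many local representatives and shrink. In particular, if $\K$ is a global chart, a $\K$-bundle is a smooth bundle on a neighborhood of $X$.

\begin{lemma}[smoothing]\label{SMOOTH}
Every continuous real or complex vector bundle $F$ on $\X$ is isomorphic to the restriction of a $\K$-bundle with a metric.
\end{lemma}

\begin{proof}
Give $F$ a metric. Cover $X$ by finitely many open sets $U_i$ over which there are isometries $\tau_i:F\to H_i$, where $H_i$ is the $\K$-bundle defined by a representation of some $G_{p_i}$. Choose continuous functions $\chi_i$ with compact support in $U_i$ and $\sum\chi_i^2=1$. The matrix $\Pi_{ij}:=\chi_i\chi_j\tau_i\tau_j^{-1}$ is at each point an orthogonal projection with image isomorphic to $F$.

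Approximate $\Pi$ within $1/4$ by a self-adjoint matrix $\Pi'$ whose entries are $\A$-sections with compact support in $U_i\cap U_j$. Near $x$, only the $H_i$ with $x\in U_i$ are involved. The spectral projection of $\Pi'$ for the eigenvalues above $1/2$ is a smooth function of its entries. So its image is a $\K$-bundle. Orthogonal projection identifies the images of the two projections over $\X$.
\end{proof}

\subsection{Patching}

\begin{lemma}[patching]\label{PATCH}
Let $X$ lie in the orbit space of an orbifold $V$, and let $\mathcal S$ be a sheaf of sets on an open set $U\subset X$. Suppose each point of $U$ has a neighborhood $U'$ with the following properties:
\begin{enumerate}[(a)]
\item $\mathcal S(U')\neq\emptyset$;
\item two sections $a,b$ over an open subset of $U'$ have a combination $\chi a+(1-\chi)b$ for each smooth $\chi:V\to[0,1]$. It is compatible with restriction, equals $a$ where $\chi$ is locally $1$, and equals $b$ where $\chi$ is locally $0$.
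\end{enumerate}
Then $\mathcal S$ has a section near each compact subset of $U$.
\end{lemma}

\begin{proof}
Let $a$ be defined on a neighborhood $N$ of a compact set $A$. Let $B\subset U'$ be compact and $b\in\mathcal S(U')$. Choose $\chi$ equal to $1$ near $A$, with $X\cap\operatorname{supp}\chi\subset N$. Use $a$ where $\chi$ is locally $1$, the combination on $N\cap U'$, and $b$ on $U'\setminus\operatorname{supp}\chi$. This is a section near $A\cup B$. Now induct over a finite cover.
\end{proof}

The next lemma is where the tangent bundle condition is used.

\begin{lemma}[bundle maps]\label{BUNDLEMAP}
Let $\iota:\K|_U\to C$ and $\iota':\K|_U\to C'$ be germ embeddings. Let $f:V\to V'$ be a neat map, defined near $U$, with $f\iota=\iota'$. Near each compact subset of $U$ there is a bundle map $\hat f:E\to f^*E'$ with
$$\hat fs=f^*s',\qquad \hat f\hat\iota=\hat\iota'.$$
If $df:T^\circ_xV\to T^\circ_xV'$ is onto at a zero $x$, then $\hat f_x$ is onto and $ds:\ker df_x\to\ker\hat f_x$ is an isomorphism.
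\end{lemma}

\begin{proof}
The two equations are affine in $\hat f$. By Lemma \ref{PATCH} it suffices to solve them near a point $p$. Take a neat equivariant retraction $\pi:\tilde V\to\tilde V_p$. Take an equivariant splitting $E=\pi^*E_p\oplus N$ extending $\hat\iota_p$, with $N$ a fixed representation, and write $s=(s_1,t)$. Then $t$ vanishes on $\tilde V_p$. By the tangent bundle condition, $(\pi,t)$ is a coordinate system near $o_p$.

Extend $\hat\iota'_p$ to an equivariant map $\alpha:\pi^*E_p\to f^*E'$. The section $f^*s'-\alpha s_1$ vanishes where $t=0$. By Hadamard's lemma it equals $\beta t$ for a bundle map $\beta$, which is equivariant after averaging. Put $\hat f:=(\alpha,\beta)$. The second equation holds at $p$, and at nearby $q$ because $\iota_q$ and $\iota'_q$ factor through $\phi_{pq}$.

Both $\iota_x$ and $\iota'_x$ induce quasi-isomorphisms, so $(df,\hat f)$ is one too. This implies the last assertion.
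\end{proof}

\section{The existence of a global chart}

We use the following form of \cite[Theorem 1.1 and Corollary 1.2]{Pa}.

\begin{theorem}[Pardon]\label{PARDON}
A compact orbispace carries a regular bundle. Consequently it is the quotient stack of a space by a unitary group.
\end{theorem}

\begin{theorem}\label{EXIST}
Every Kuranishi structure is refined by a global chart.
\end{theorem}

\begin{proof}
By Lemma \ref{GERMS} we need only a germ embedding.

(1) \emph{An ambient orbifold without boundary.} By Theorem \ref{PARDON} and Lemma \ref{SMOOTH} there is a Hermitian $\K$-bundle with faithful fibers, say of rank $n$. Put $G:=U(n)$. Near $p$ the bundle comes from $V_p$, and its unitary frames form a $G$-manifold $P_p=G\times_{G_p}\tilde V_p$. For $q$ near $p$ we obtain compatible germs of equivariant embeddings $P_q\to P_p$. Equivariant maps from these germs to a representation of $G$ are the sections of an associated $\K$-bundle. So they can be multiplied by cutoff functions and extended by zero.

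By the Mostow--Palais theorem \cite{Br}, $P_p$ has, near its central orbit, an equivariant smooth embedding $j_p$ in a representation $W_p$. Choose finitely many $p_i$, and a partition of unity $\chi_i$ in $\A$ supported in the domains of the $j_{p_i}$. Put
$$\iota:=(\chi_i,\ \chi_ij_{p_i})_i,\qquad\text{with values in } W:=\bigoplus_i(\R\oplus W_{p_i}).$$
Where $\chi_i\neq0$, division recovers $j_{p_i}$. Hence each germ $\iota_q:P_q\to W$ is an equivariant smooth embedding, and distinct points of $X$ go to distinct orbits.

Let $M$ be the quotient by $G$ of the open set in $W$ where stabilizers are finite. We have compatible germs of immersions $\iota_q:V_q\to M$, bijective on isotropy groups, which embed $X$ in the orbit space of $M$. Since each $V_q$ is effective, $M$ is effective near $X$.

(2) \emph{The corners.} At $x\in X$ consider $G_x$-equivariant families of germs of functions $b_a$ on the uniformizer of $M$. They are indexed by the local faces $a$ of $\tilde V_x$, and $b_a\circ\iota_x$ is required to be a defining function of $a$. At a nearby $y\in X$, keep those $b_a$ that vanish at $y$. Coordinate changes are neat, so this is a family of the same kind at $y$. We obtain a sheaf on $X$.

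It has local sections: extend the boundary coordinates of $\tilde V_x$ and average. Convex combinations of defining functions are defining functions. So Lemma \ref{PATCH} gives a global section. At $x$ the $db_a$ are independent, because their restrictions to $\tilde V_x$ are. The inequalities $b_a\geq0$ therefore define, near $X$, an orbifold with corners $V\subset M$. Each $\iota_x:V_x\to V$ is now neat.

(3) \emph{The bundle and the section.} A \emph{model} near a subset of $X$ is a bundle with a section $(E,s)$ on a neighborhood in $V$, together with a germ embedding of $\K$ covering $\iota$. Its zero set is required to be the part of $X$ in that neighborhood.

Models exist near each $p$. Indeed, take a neat equivariant retraction $\pi:\tilde V\to\tilde V_p$, and an equivariant map $t$ to the normal representation $N_p$ that cuts out $\tilde V_p$ transversely. Put $E:=\pi^*E_p\oplus N_p$ and $s:=(\pi^*s_p,t)$.

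Suppose models are given near compact sets $A$ and $B$. Lemma \ref{BUNDLEMAP} with $f=\mathrm{id}$ gives an isomorphism between them near $A\cap B$, respecting the sections and the embeddings. Choose neighborhoods of $A$ and $B$ whose intersection lies in its domain, and glue. This is a model near $A\cup B$. Only two models are glued at a time, so there is no cocycle condition. Induction over a finite cover gives a model near $X$.
\end{proof}

\section{Independence of choices}

\begin{theorem}\label{UNIQUE}
Let $\iota:\K\to C$ and $\iota':\K\to C'$ be germ embeddings in global charts. After shrinking $C$ and $C'$, there are bundles $F$ and $F'$ and an isomorphism near $X$ from $C[F]$ to $C'[F']$ that carries $\iota$ to $\iota'$.
\end{theorem}

\begin{proof}
All constructions take place near $X$.

(1) \emph{A neat map $f:V\to V'$ with $f\iota=\iota'$.} A germ of such a map has no nontrivial $2$-automorphism, since $\iota'_x$ has none. So isomorphism classes of such germs form a sheaf on $X$. A section near $p$ is $\iota'_p\pi$, where $\pi$ is a neat retraction onto $V_p$.

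Fix linear charts at $p$ and lifts of $\iota_p,\iota'_p$. Each local section has a unique lift $\tilde f:\tilde V\to\tilde V'$ intertwining these lifts on the germs $S_z$, and $\tilde f$ is equivariant. A convex combination of two such lifts has the same properties. It is also neat, because both lifts match the faces in the way prescribed by $\iota$ and $\iota'$. Lemma \ref{PATCH} gives $f$.

(2) \emph{Stabilizing to a submersion, as in \cite{AMS}.} There is a neat map $e:{}^bTV'\to V'$ that is the identity on the zero section, with vertical derivative there equal to ${}^bTV'\to TV'$. In a linear chart take $e(x,y;\xi,\eta)=((x_a\exp\xi_a)_a,\ y+\eta)$, and patch as in (1).

Put $F:=f^*({}^bTV')$ and $C'':=C[F]$, and continue to write $\iota$ for the embedding of $\K$ in $C''$. The map $g(v,\xi):=e(f(v),\xi)$ from $V''$ to $V'$ is neat, satisfies $g\iota=\iota'$, and is onto on $T^\circ$ at the points of $X$. Lemma \ref{BUNDLEMAP} gives a surjection $\hat g:E''\to g^*E'$ with $\hat gs''=g^*s'$ and $\hat g\hat\iota=\hat\iota'$. Let $N:=\ker\hat g$.

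(3) \emph{A splitting.} There is $\sigma:g^*E'\to E''$ with $\hat g\sigma=1$ and $\sigma\hat\iota'=\hat\iota$. Locally, choose $\sigma_0$ satisfying the second equation and $\sigma_1$ satisfying the first, and take $\sigma_0+\sigma_1(1-\hat g\sigma_0)$. Both equations are affine, so Lemma \ref{PATCH} applies.

Write $s''=\sigma g^*s'+t$, with $t$ a section of $N$. Then $t$ vanishes on the image of each $\iota_x$. By Lemma \ref{BUNDLEMAP}, $dt:\ker dg_x\to N_x$ is an isomorphism for all $x\in X$.

(4) \emph{The isomorphism.} By Lemma \ref{SMOOTH}, $N|_\X$ extends to a smooth bundle $F'$ on $V'$. A smooth approximation to the isomorphism over $\X$ identifies $N$ with $g^*F'$. The map $(g,t):V''\to F'$ is neat. At the points of $X$ it is a local diffeomorphism and is bijective on isotropy groups, and it is the identity on $X$. Since $X$ is compact, it is an isomorphism between neighborhoods of $X$. The splitting $E''=g^*E'\oplus N$ carries $s''$ to $(s',\tau)$, and carries $\iota$ to $\iota'$ followed by the zero section.
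\end{proof}

\begin{corollary}\label{CLASS}
Let $C_i$ be a global chart refining $\K_i$ for $i=1,2$. Then $\K_1$ and $\K_2$ have a common refinement if and only if $C_1$ and $C_2$ are stably isomorphic. Hence having a common refinement is an equivalence relation. Each class contains a structure as in \cite{Y1}, and two such structures are equivalent in the sense of \cite{Y1} exactly when they lie in one class.
\end{corollary}

\begin{proof}
Let $\K$ be a common refinement and $C$ a global chart refining $\K$. By composition each $\K_i$ has a germ embedding in $C$. Theorem \ref{UNIQUE} makes both $C_i$ stably isomorphic to $C$. Conversely, a common stabilization of $C_1$ and $C_2$ receives germ embeddings of both $\K_i$. It refines them by Lemma \ref{GERMS}.

For the last assertions, replace this global chart by the open substructure of Remark \ref{YANG}(2). In Lemma \ref{GERMS} choose $N_p$ so small that $\iota_p(N_p)$ lies in the chart at $p$ of that substructure. By Remark \ref{YANG}(1), all structures in the resulting refinement diagrams are then of the kind used in \cite{Y1}.
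\end{proof}

An orientation of $\K$ is a compatible orientation of the lines $\det TV_x\otimes\det E_x^*$ along $\X$. It passes through embeddings. On one oriented global chart without boundary, small transverse multisectional perturbations exist and have compact zero sets. Any two of these zero sets are oriented cobordant as weighted branched spaces \cite{FO,CMS}.

\begin{corollary}\label{PERT}
Let $\K$ be oriented and without boundary. The cobordism class of the zero set of a small transverse perturbation of a global chart refining $\K$ is independent of all choices, and is unchanged when $\K$ is refined.
\end{corollary}

\begin{proof}
If $s'$ is a transverse perturbation on $C$, then $\pi^*s'\oplus\tau$ is one on $C[F]$ with the same oriented zero set. The isomorphism in Theorem \ref{UNIQUE} respects the embeddings of $\K$, and hence the orientations. So any two choices can be compared on one chart. Finally, a global chart refining a refinement of $\K$ also refines $\K$.
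\end{proof}

\specialsection*{THE SIZE OF A GLOBAL CHART}

\section{Regular bundles of optimal rank}

In this section $\X$ is any compact metrizable orbispace as in Theorem \ref{REGULAR}, with orbit space $X$. We prove the existence part of that theorem. For $L=1$ the trivial line bundle suffices, so let $L\geq2$. We use Segal's equivariant $K$-theory \cite{Se}.

\subsection{Reduction to a finite complex}

By Theorem \ref{PARDON}, $\X=[P/G]$ with $G$ a unitary group and $P$ compact.

\begin{lemma}\label{COMPLEX}
There is an equivariant map from $P$ to a finite $G$-CW complex $Y$ with $\dim Y/G\leq d$, all of whose stabilizers have orders dividing $L$.
\end{lemma}

\begin{proof}
Finitely many invariant open sets covering $P$ map equivariantly to orbits $G/H_i$, with the $H_i$ isotropy groups of $\X$. Embed these orbits in representations. The formula in step (1) of Theorem \ref{EXIST} gives an equivariant map from $P$ to a representation. Its image lies in the open set where each stabilizer is conjugate to a subgroup of some $H_i$. That set is a $G$-CW complex by \cite{Il}, and the image lies in a finite subcomplex.

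Let $G/H\times\mathbb D^n$ be a cell of top dimension $n>d$, and take a smaller closed disk inside $\mathbb D^n$. On its preimage, the disk coordinate is a map from a closed subset of $X$ to an $n$-disk. Since $\dim X<n$, we can replace it by a map into the boundary sphere, unchanged where it already lay there \cite[Chapter VI]{HW}. Keep the coordinate in $G/H$. The new map misses the center of the cell, so radial retraction removes the cell. Repeat.
\end{proof}

Regular bundles pull back to regular bundles, so we work on $Y$. Let $u$ be a function of the order of a group element. We call $u$ \emph{realized} if some class in $K_G(Y)$ has character $u$ at every point. Realized functions form a ring. Let $\delta$ be $1$ at the identity and $0$ elsewhere. On a stabilizer $H$, the function $L\delta$ is $L/|H|$ times the regular character.

\subsection{Adams operations}

\begin{lemma}\label{ADAMS}
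Let $q\geq2$ satisfy $q^2\equiv q\pmod L$. Suppose $u$ is a virtual character of each stabilizer and $u(g^q)=u(g)$ for all $g$ in each stabilizer. Then $\prod_{i=1}^k(q^i-1)\cdot u$ is realized.
\end{lemma}

\begin{proof}
Let $\psi:=\psi^q$. On $R(H)$ it acts by $\psi_H\chi(g)=\chi(g^q)$, so $\psi_H^2=\psi_H$. The group $\tilde K_H(S^n)=R(H)\otimes\tilde K(S^n)$ is zero for odd $n$. For $n=2i$ it is free, and $\psi$ acts as $q^i\psi_H$. Write $Y^n$ for the skeleta. We need two facts.

(a) A $\psi$-fixed class on $Y^n$ realizing a multiple of $u$ extends to $Y^{n+1}$. Indeed, it extends over a cell if its pullback to $G/H\times S^n$ comes from $R(H)$. For $n=0$ this holds because the characters agree. For $n>0$ the reduced part of the pullback is fixed by $\psi$. It is then divisible by every power of $q$, and so is zero. The extension realizes the same function, since the stabilizer of a cell is contained in those of its boundary points.

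(b) The kernel of $K_G(Y^n)\to K_G(Y^{n-1})$ is a quotient of a sum of groups $\tilde K_H(S^n)$. It is zero for odd $n$, and is killed by $\psi(q^i-\psi)$ for $n=2i$.

Start with the $\psi$-fixed class $u$ on $Y^0$, and extend by (a). On passing to an odd skeleton, the extension is still $\psi$-fixed by (b). On passing to $Y^{2i}$ with $i\leq k$, an extension $\xi$ has $(\psi-1)\xi$ in the kernel in (b). Replace $\xi$ by $\psi(q^i-\psi)\xi$. This class is $\psi$-fixed, and its character has been multiplied by $q^i-1$. The final extension, to $Y^{2k+2}=Y$, need not be $\psi$-fixed.
\end{proof}

For one case we need the following result \cite[Theorem A]{AW}.

\begin{theorem}[Antieau--Williams]\label{AWTHM}
On a finite connected CW complex of dimension at most $2k+2$, let $\alpha$ be a Brauer class of period $n$. Then its index, the greatest common divisor of the ranks of the $\alpha$-twisted vector bundles, divides $D_k(n)$.
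\end{theorem}

\begin{proposition}\label{REALIZED}
The function $LD\,\delta$ is realized.
\end{proposition}

\begin{proof}
The integers $n$ for which $n\delta$ is realized form a subgroup of $\Z$. It suffices to find, for each prime $\ell$, such an $n$ with $v_\ell(n)\leq v_\ell(LD)$.

(1) \emph{$\ell\nmid L$.} Apply Lemma \ref{ADAMS} to $u=L\delta$, with $q\equiv1\pmod L$ and $\ell\mid q$. The resulting $n$ is prime to $\ell$.

(2) \emph{$\ell\mid L$, and either $\ell$ is odd or $4\mid L$.} Take $u=L\delta$ and $q=1+L$. Then $v_\ell(q^i-1)=v_\ell(L)+v_\ell(i)$, so $v_\ell(n)=v_\ell(LD)$.

(3) \emph{$\ell=2$ and $L\equiv2\pmod4$.} Let $u(g):=L/2$ if $g^2=1$, and $u(g):=0$ otherwise. A nilpotent subgroup of a stabilizer is a product of a group of order at most $2$ and a group of odd order. There $u$ is a multiple of the regular character of the second factor. By Brauer's characterization of characters, $u$ is a virtual character of each stabilizer. Take $q$ even with $q\equiv1\pmod{L/2}$. Then $g^q$ is the odd-order part of $g$, so $u(g^q)=u(g)$. Lemma \ref{ADAMS} realizes $n'u$ for an odd $n'$.

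Let $\sgn(g)$ be $1$ if $g$ has odd order and $-1$ otherwise. On a group whose order is not divisible by $4$, this is the sign of the regular permutation representation, so it is a homomorphism. We claim that $D_k(2)\sgn$ is realized.

Cover $Y$ by tubes carrying equivariant Euclidean line bundles $\Lambda_i$ with character $\sgn$. On overlaps, $\Hom(\Lambda_j,\Lambda_i)$ descends to $Y/G$. After refining the cover, these line bundles are trivial, so we can choose isometries $g_{ij}:\Lambda_j\to\Lambda_i$. The signs $c_{ijl}=g_{ij}g_{jl}g_{li}$ form a \v Cech cocycle on $Y/G$, whose Brauer class has period $1$ or $2$. If $(W_i)$ is a $c$-twisted complex bundle on $Y/G$, the $W_i\otimes\Lambda_i$ glue to a $G$-bundle on $Y$. Its character is $(\rank W_i)\sgn$. Theorem \ref{AWTHM}, applied to each component, proves the claim.

The product $n'u\cdot D_k(2)(1+\sgn)$ is therefore realized. It equals $n'LD_k(2)\,\delta$, and $v_2(n'LD_k(2))=v_2(LD)$.
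\end{proof}

\subsection{From classes to bundles}

\begin{proof}[Proof of existence in Theorem \ref{REGULAR}]
Write the class of Proposition \ref{REALIZED} as $[A]-[B]$. At every point, each irreducible representation occurs in $A$ at least $D$ more times than in $B$. So the equivariant injections between the fibers form a product of complex Stiefel manifolds, each $2D$-connected. Since $2D\geq2^{k+1}\geq d$, we can construct an equivariant injection $B\to A$ cell by cell. The quotient is regular of rank $LD$.
\end{proof}

For odd $L$ there is a more economical real version.

\begin{proposition}\label{REAL}
Let $L$ be odd and $d\leq m\leq D$. Then $\X$ carries a real bundle of rank $(L-1)D+m$ whose fiber at each point contains $m$ copies of the real regular representation.
\end{proposition}

\begin{proof}
Repeat Lemma \ref{ADAMS} in $KO_G$, with $u=L\delta$ and $q$ even, $q\equiv1\pmod L$. As $|H|$ is odd, $\widetilde{KO}_H(S^n)$ is the sum of $\widetilde{KO}(S^n)$ and copies of $\tilde K(S^n)$. Let $n\geq1$. The torsion subgroup is $0$ or $\Z/2$, and $\psi$ kills it because $q$ is even. The quotient by torsion is zero for odd $n$. For even $n$, complexification shows that $\psi$ acts on it as $q^{n/2}$.

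So $\psi$ fixes no nonzero element, and $\psi(q^{\lceil n/2\rceil}-\psi)=0$. Extend over each skeleton and apply this operator, as before. We obtain a real class whose character is an odd multiple of $L\delta$. The underlying real class of Proposition \ref{REALIZED} has character $2LD\,\delta$. An integer combination of the two has character $LD\,\delta$.

Subtract a trivial bundle of rank $D-m$. At a point with stabilizer $H$, the result is $m\R[H]$ plus the genuine representation $(LD/|H|-m)\R[H]-(D-m)\R$. Every multiplicity is at least $m\geq d$. The relevant real and complex Stiefel manifolds are thus $(d-1)$-connected, and the class is represented by a bundle as above.
\end{proof}

\section{Obtaining a small global chart}

The next argument is an equivariant form of the bound of Forster and Swan on the number of generators of a module \cite{Sw}.

\begin{lemma}\label{REDUCE}
Let $C=(V,E,s)$ be a global chart with $\dim X\leq d$ and $\dim O_x\leq r$ for all $x$. Put $m:=r+d+1$. Let $F$ be a real bundle on $\X$ with $F_x\supset\R[G_x]^m$ for all $x$. Then $C$ is stably isomorphic to a global chart whose bundle has the same rank as $F$.
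\end{lemma}

\begin{proof}
(1) \emph{A map $\lambda:F\to E|_\X$ that is onto every obstruction space.} The spaces $O_x$ are the cokernels of a continuous bundle map ${}^bTV\to E$ over $\X$. Fixing its rank and the isotropy type defines locally closed subsets of $X$. So $X$ is a countable union of compact sets $A$ with the following property. The set $A$ lifts to a uniformizer with constant stabilizer $H$, and over the lift $F$ and the cokernel are constant representations $F_A$ and $O_A$.

Let $\mathcal B$ be the Banach space of continuous bundle maps $F\to E$ over $\X$. Evaluating on the $m$ generators of $\R[H]^m\subset F_A$ gives a bounded linear map $\mathcal B\to C^0(A,O_A^m)$. It is onto, by Tietze extension, averaging and cutting off. Hence it is open.

The $m$-tuples that do not span $O_A$ form an algebraic set of codimension at least $m-r+1>d$. The maps from $A$ that avoid this set are open and dense. For density, approximate by a map factoring through a polyhedron of dimension at most $d$, and use general position. By Baire's theorem, one $\lambda\in\mathcal B$ works for all $A$.

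By Lemma \ref{SMOOTH} and approximation, we may take $F$ and $\lambda$ to be smooth near $X$.

(2) \emph{The chart.} By (1), the section $s(v)-\lambda(w)$ on the total space of $F$ is transverse along every stratum at the points of $X$. Near $X$ its zero set $V'$ is therefore a neat suborbifold. Let $E'$ be the pullback of $F$ to $V'$, and let $s'(v,w):=w$. The zero set of $s'$ is $X$.

The representation $T^\circ_xV'$ surjects onto $\ker(F_x\to O_x)$. This kernel contains $\R[G_x]^{m-r}$, so $V'$ is effective near $X$. The bundle map $w\mapsto(\lambda w,w)$ embeds $(V',E',s')$ in $C[F]$; the tangent bundle condition is the transversality just noted. Theorem \ref{UNIQUE} shows that $(V',E',s')$ is stably isomorphic to $C[F]$.
\end{proof}

\begin{corollary}\label{SMALL}
Theorem \ref{MAIN}\textup{(4)} holds.
\end{corollary}

\begin{proof}
Start with the chart of Theorem \ref{EXIST}. Let $F$ be the real bundle underlying $a:=\lceil(r+d+1)/2D\rceil$ copies of a regular bundle of rank $LD$. Its fibers contain $2aD\geq r+d+1$ copies of $\R[G_x]$. Its rank is $2aLD\leq L(2D+r+d)$. Apply Lemma \ref{REDUCE}. For odd $L$ and $D>r+d$, use Proposition \ref{REAL} with $m=r+d+1$ instead.
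\end{proof}

\section{The bounds cannot be improved}

Let $L\geq2$, and let $x\in H^2(\CP^k;\Z)$ be the hyperplane class. The self-map $[z_j]\mapsto[z_j^{L+1}]$ of $\CP^k$ multiplies $x$ by $L+1$. Let $T$ be a finite polyhedron of dimension $2k+1\leq d$ homotopy equivalent to its mapping torus, and let $j:\CP^k\to T$ be the fiber.

By the Wang sequence, the image of $j^*$ consists of the classes fixed by the self-map, with any coefficients. Therefore:
\begin{enumerate}[(a)]
\item some $c\in H^2(T;\Z/L)$ has $j^*c=x\bmod L$;
\item $j^*$ vanishes on rational cohomology of positive degree.
\end{enumerate}
Let $\mathcal G\to T$ be the $\mu_L$-gerbe with class $c$. It is a compact orbispace with all isotropy groups equal to $\mu_L$. A complex bundle on it splits into subbundles on which $\mu_L$ acts with a fixed weight.

\begin{lemma}\label{GERBE}
If $w$ is prime to $L$, the rank $N$ of any bundle $W$ of weight $w$ on $\mathcal G$ is divisible by $D_k(L)$.
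\end{lemma}

\begin{proof}
Assume $N>0$. By (a), $j^*\mathcal G$ is the gerbe of $L$-th roots of $\mathcal O(1)$. It carries a line bundle $\Lambda$ of weight one with $\Lambda^{\otimes L}=\mathcal O(1)$. Thus $j^*W=W_0\otimes\Lambda^{\otimes w}$ for a bundle $W_0$ on $\CP^k$. The bundle $W^{\otimes L}$ descends to $T$, so (b) gives
$$\ch(W_0)^Le^{wx}=j^*\ch(W^{\otimes L})=N^L.$$
Put $t:=e^x-1$. Taking the $L$-th root with constant term $N$ gives
$$\ch(W_0)=Ne^{-wx/L}=N(1+t)^{-w/L}.$$
But $\ch K(\CP^k)=\Z[t]/(t^{k+1})$. So the coefficient of $t^k$, which is
$$\pm N\,\frac{w(w+L)\cdots(w+(k-1)L)}{L^k\,k!},$$
is an integer. The product in the numerator is prime to $L$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of optimality in Theorem \ref{REGULAR}]
A regular bundle of rank $n$ on $\mathcal G$ has a weight one summand of rank $n/L$. So $LD$ divides $n$. For orders at most $m$, take the disjoint union of these gerbes over the largest powers $\ell^a\leq m$ of the primes $\ell\leq m$. The product of the numbers $\ell^aD_k(\ell^a)$ is $LD_k(L)$ for $L=\operatorname{lcm}(1,\dots,m)$.
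\end{proof}

\begin{remark}
For $k\geq1$, Lemma \ref{GERBE} and Theorem \ref{AWTHM} show that the Brauer class of $\mathcal G$ has period $L$ and index exactly $D_k(L)$. So the bound of Antieau and Williams is attained for every period and dimension. Earlier cases are surveyed in \cite{AW}, and Crowley and Gu \cite{CG} treat $\ell$-primary classes, $\ell$ odd, in dimensions at most $2\ell+2$.

For $L=4$ and $k=3$, the series
$$(1+t)^{-1/4}=1-\tfrac14t+\tfrac5{32}t^2-\tfrac{15}{128}t^3+\cdots$$
gives index $128$. This conflicts with the upper bound $64$ stated for that case in \cite{Gu}. Nothing in this paper relies on \cite{Gu}.
\end{remark}

\begin{proposition}\label{LARGE}
Theorem \ref{MAIN}\textup{(5)} holds.
\end{proposition}

\begin{proof}
Both examples have the following form. Let $\mathcal U$ be an open subset of a Euclidean space, or a gerbe over one. Let $X$ be a compact subset of its orbit space, and $\rho\geq0$ a smooth function vanishing exactly on $X$. Let $W\to\mathcal U$ be a smooth Euclidean bundle with an endomorphism $A$. On the total space $V$ of $W$ take
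$$E:=W\oplus\R\oplus\R^b,\qquad s(u,w):=(A(u)w,\ \rho(u)+|w|^2,\ 0).$$
The zero set is $X$, and $d\rho=0$ there. Hence $O_u=\operatorname{coker}A(u)\oplus\R^{b+1}$. By Corollary \ref{CLASS}, any global chart $(V',E',s')$ in the same class has the same orbispace, and $E'$ surjects onto the same obstruction spaces. This surjection is continuous on any set where $A$ has constant rank.

(1) \emph{$L\geq2$.} Embed $X:=T$ in $\R^{4k+3}$, and pull $\mathcal G$ back to a neighborhood retracting onto $T$. Call the result $\mathcal U$. Let $W$ be the real bundle underlying a smooth regular bundle on $\mathcal U$, obtained by pulling one back from $\mathcal G$ and smoothing. Then $V$ is effective.

Near a point $u_0\in T$, let $\Pi$ be an invariant orthogonal projection of $W$ onto one copy of $\R[\mu_L]$. Put $A:=1-\beta\Pi$, where $\beta$ is a bump function equal to $1$ at $u_0$, and put $b:=r-L-1$. All obstruction spaces have dimension at most $r$. At $u_0$ the dimension is $r$, and the obstruction space contains $\R[\mu_L]$.

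Thus $\rank E'\geq r$, and every weight occurs in $E'\otimes\mathbb C$ over the connected gerbe $\mathcal G$. By Lemma \ref{GERBE}, each of the $\varphi(L)$ weights prime to $L$ contributes rank at least $D$.

(2) \emph{$L=1$.} Embed $\RP^{d-1}$ in a hyperplane of a Euclidean space $\mathcal U$. Let $X$ be the cone over it from a point off the hyperplane. Take $W:=\R^d$ and $b:=r-2$. On a tubular neighborhood of $\RP^{d-1}$, let $\Pi$ project onto the tautological line $\gamma$. Put $A:=1-\beta\Pi$, with $\beta$ supported in that neighborhood and equal to $1$ on $\RP^{d-1}$.

Since $X$ is contractible, $E'|_X$ is trivial. Over $\RP^{d-1}$ it surjects onto $\gamma\oplus\R^{r-1}$. The kernel has total Stiefel--Whitney class $(1+w_1(\gamma))^{-1}$, which is nonzero in degree $d-1$. Hence $\rank E'\geq r+d-1$.
\end{proof}

\section{Subtleties and remaining questions}

\begin{enumerate}[(A)]
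\item Theorem \ref{MAIN}(4) bounds a representative of the class of $\K$. No such bound can hold for a refinement, which must contain the given charts however large they are. By Theorem \ref{UNIQUE}, a stabilization of the small chart refines $\K$.

\item The exponential size is a global effect. In the example for $L\geq2$, the kernels of $ds$ have dimension at most $4k+3+L$, and one can take $r=L+1$. Yet every global chart in the class has rank at least $\varphi(L)L^k$.

\item The rank in Theorem \ref{REGULAR} is exact. For global charts we have not found the exact worst-case rank. For fixed $r\geq L+1$ and $d\to\infty$, its ratio to $D_k(L)$ tends to $L-1$ when $L$ is an odd prime. For general $L\geq2$ we have only shown that its limit points lie between $\varphi(L)$ and $2L$.

\item We treat one compact space at a time. Floer theory needs charts on a family of spaces that are compatible with product decompositions of their faces, and we do not construct such families here.
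\end{enumerate}

\end{document}
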